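\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\rL}{\operatorname{L}}
\newcommand{\rC}{\operatorname{C}}
\newcommand{\rB}{\operatorname{B}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\Lim}{\operatorname{Lim}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\proj}{\operatorname{proj}}
\newcommand{\ovt}{\mathbin{\overline\otimes}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cU}{\mathscr U}
\newcommand{\cR}{\mathscr R}
\newcommand{\cL}{\mathscr L}
\newcommand{\cN}{\mathscr N}
\newcommand{\cV}{\mathscr V}
\newcommand{\cT}{\mathscr T}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fB}{\mathfrak B}
\newcommand{\dd}{\mathop{}\!\mathrm d}

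\newtheorem{introresult}{Theorem}
\renewcommand{\theintroresult}{\Alph{introresult}}
\newtheorem{introcorollary}[introresult]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{W$^*$-superrigidity of twin building lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L10, 46L36, 20G44, 20E42, 22D25}
\keywords{Kac--Moody groups, twin building lattices, W$^*$-superrigidity, Connes' rigidity conjecture, group von Neumann algebras}

\begin{abstract}
Let $\Gamma$ be a Kac--Moody lattice over a finite field, taken modulo its center, whose Weyl group is infinite, irreducible and non-affine. We prove that $\Gamma$ is W$^*$-superrigid: every isomorphism between $\rL(\Gamma)$ and the von Neumann algebra of a countable group comes from a group isomorphism, a character and an inner automorphism. In particular, Connes' rigidity conjecture holds for the finitely presented simple Kazhdan groups of Caprace and R\'emy. The buildings need not be hyperbolic, and neither property~(T) nor the Howe--Moore property is used.

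We establish a superrigidity criterion for irreducible lattices in products of two totally disconnected groups, in terms of the position of two commensurated subgroups under the comultiplication. We then verify it for lattices in products of non-affine buildings by means of operator-valued stationary measures at infinity.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Kac--Moody groups and Connes' rigidity conjecture}

Let $\Gamma$ be a countable group and let $\rL(\Gamma)$ be the von Neumann algebra generated by its left regular representation $(u_g)_{g\in\Gamma}$. We say that $\Gamma$ is \emph{W$^*$-superrigid} if the following holds. Whenever $\rL(\Gamma)$ is identified with the von Neumann algebra of a countable group $\Lambda$, with canonical unitaries $(v_\lambda)_{\lambda\in\Lambda}$, there are an isomorphism $\varphi:\Lambda\to\Gamma$, a character $\chi:\Lambda\to\mathbb T$ and a unitary $w\in\rL(\Gamma)$ such that
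\begin{equation}\label{eq:standard}
v_\lambda=\chi(\lambda)\,w\,u_{\varphi(\lambda)}\,w^*\qquad(\lambda\in\Lambda).
\end{equation}

Connes conjectured that icc groups with property~(T) are determined by their von Neumann algebras \cite{Co82}. The first W$^*$-superrigid groups were found by Ioana, Popa and Vaes \cite{IPV13}, and the first ones with property~(T) by Chifan, Ioana, Osin and Sun \cite{CIOS23}. The conjecture in its full generality has been disproved by Zhou \cite{Zh26} and, independently, by OpenAI. On the positive side, the preprint \cite{OAI26} classifies the finite index bimodules of the factors of property~(T) lattices over local fields of characteristic zero. It relies on the flag varieties of the ambient algebraic groups. This paper treats the main family of non-linear analogues of higher rank lattices.

A split Kac--Moody group over $\F_q$ acts on a twin building $(X_+,X_-)$ whose type is its Weyl group $(W,S)$. Let $\Gamma$ be its quotient by the finite kernel of this action, which is the center in the simply connected case. If
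\begin{equation}\label{eq:growth}
\sum_{w\in W}q^{-\ell(w)}<\infty,
\end{equation}
for instance if $q\geq|S|$, then $\Gamma$ is an irreducible lattice in the product $G_+\times G_-$ of its two completions. It is virtually simple when $W$ is infinite, irreducible and non-affine \cite{CR09}. For $W$ of compact-hyperbolic type and $q\geq11$, Houdayer and Le Bars \cite{HLB26} proved that the simple group $\Gamma$ is charfinite, using the Howe--Moore property of $G_\pm$ \cite{CT26}. Thus the only II$_1$ factor that such a group can generate is $\rL(\Gamma)$. We show that, conversely, the factor determines the group, and we do so in all non-affine types.

\begin{introresult}\label{thm:KM}
Assume \eqref{eq:growth}, and that $W$ is infinite, irreducible and not affine of rank at least $3$. Then $\Gamma$ is W$^*$-superrigid. The same holds for every twin building lattice with such a Weyl group.
\end{introresult}

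For most $W$ the buildings $X_\pm$ are far from hyperbolic. In type $E_{10}$, for example, they contain Euclidean buildings of dimension $8$. Combining Theorem~\ref{thm:KM} with the known properties of $\Gamma$ gives the following instances of Connes' conjecture.

\begin{introcorollary}\label{cor:connes}
Suppose that the Kac--Moody group is simply connected and that $W$ is infinite, irreducible and non-affine. Assume either that $W$ is $2$-spherical and $q>1764^{|S|}$, or that $W$ is of compact-hyperbolic type and $q\geq11$. Then $\Gamma$ is a finitely presented, simple, W$^*$-superrigid group with property~{\rm(T)}.
\end{introcorollary}

We also obtain the symmetries of the factor and the rigidity of the reduced $\rC^*$-algebra.

\begin{introcorollary}\label{cor:out}
Let $\Gamma$ be as in Theorem~\ref{thm:KM}. Then
\[
\Out(\rL(\Gamma))\cong\operatorname{Hom}(\Gamma,\mathbb T)\rtimes\Out(\Gamma),
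\]
and every countable group $\Lambda$ with $\rC^*_r(\Lambda)\cong\rC^*_r(\Gamma)$ is isomorphic to $\Gamma$.
\end{introcorollary}

\subsection{Localization and a superrigidity criterion}\label{sec:intro-criterion}

For $\eps\in\{+,-\}$, let $G_\eps$ be a second countable totally disconnected locally compact group with a compact open subgroup $K_\eps$. Let $\Gamma<G_+\times G_-$ be a lattice whose projections $p_\eps:\Gamma\to G_\eps$ are injective with dense image, and put $B_\eps=p_\eps^{-1}(K_\eps)$. We impose two conditions, for both signs.
\begin{enumerate}
\item[(A)] $G_\eps$ is nonamenable, and $G_\eps=NK_\eps$ for every nontrivial closed normal subgroup $N$.
\item[(B)] $\delta_e$ is the only conjugation invariant probability measure on $G_\eps$.
\end{enumerate}
Condition (B) is the strong icc property of Bader, Furman and Sauer \cite{BFS13}.

Suppose that $M=\rL(\Gamma)=\rL(\Lambda)$, and view both groups inside $\cU(M)$. As in \cite{IPV13}, consider the comultiplication $\Delta:M\to M\ovt M$ given by $\Delta(v_\lambda)=v_\lambda\otimes v_\lambda$. A set $F\subset\Gamma$ is \emph{$\eps$-bounded} if $p_\eps(F)$ is relatively compact. Write $P_F$ both for the projection of $\rL^2(M)=\ell^2(\Gamma)$ onto $\ell^2(F)$ and for $1\otimes P_F$. A norm bounded subset $\mathscr X$ of $M$, or of $M\ovt M$, is \emph{$\eps$-tight} if
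\[
\inf_{F\ \eps\text{-bounded}}\ \sup_{x\in\mathscr X}\|x-P_Fx\|_2=0.
\]
A subset of $\cU(M)$ is \emph{$\eps$-localized} if its image under $\Delta$ is $\eps$-tight.

\begin{introresult}\label{thm:criterion}
Assume {\rm(A)} and {\rm(B)}, and let $\rL(\Gamma)=\rL(\Lambda)$. Suppose that:
\begin{enumerate}[$(\rm i)$]
\item $B_\eps$ is $\eps$-localized for both signs $\eps$;
\item a normal subgroup of $\Lambda$ is $(+)$-localized as soon as some nonamenable $(-)$-localized subgroup of $\Lambda$ acts on it by conjugation with finite orbits.
\end{enumerate}
Then \eqref{eq:standard} holds for some $\varphi$, $\chi$ and $w$.
\end{introresult}

The main step is a commutation theorem. Condition (i) produces commensurated subgroups $\Sigma_\pm<\Lambda$ that correspond to $B_\pm$. For each sign, consider the operators on $\rL^2(M)$ that commute with $\Sigma_\eps$ on the left and with $B_\eps$ on the right. When $\Lambda=\Gamma$ these are functions on $G_\eps$. In general it is not clear that operators of opposite signs commute. We encode the failure of commutation by a finite measure on $G_-$ that is invariant under conjugation by the lattice $B_+$. Condition (B) then forces this measure to sit at the identity.

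\subsection{Lattices in products of buildings}

Call a pair $(X,G)$ \emph{admissible} if:
\begin{itemize}
\item $X$ is a thick locally finite building of finite rank, whose Weyl group is infinite, irreducible and not affine of rank at least $3$;
\item $G$ is a closed group of type-preserving automorphisms of $X$, and $G$ and all its nontrivial closed normal subgroups are transitive on chambers.
\end{itemize}
The second condition holds if $G$ is chamber-transitive and topologically simple. It also holds if $G$ is strongly transitive \cite[Lemma~6.61]{AB08}. Theorem~\ref{thm:KM} is a special case of the next result, which needs no twinning.

\begin{introresult}\label{thm:buildings}
Let $(X_+,G_+)$ and $(X_-,G_-)$ be admissible. Every lattice in $G_+\times G_-$ whose two projections are injective with dense image is W$^*$-superrigid.
\end{introresult}

To check the hypotheses of Theorem~\ref{thm:criterion}, we run a random walk on one factor and record the position of its image under $\Delta$ in $X_+\times X_-$. In the limit we obtain a stationary operator-valued measure. If the walk escapes in both buildings, this measure is invariant under the other factor. The geometric input is a dichotomy. A point at infinity either lies in the boundary of a proper residue, or determines a finite subset of the combinatorial compactification. Stationarity takes care of the points of the first kind, and L\'ecureux's amenability theorem \cite{Le10} of those of the second kind.

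This dichotomy fails for Euclidean buildings of dimension at least $2$, and we make no claim about them. We do not treat amplifications of $\rL(\Gamma)$ either.

\subsection{Outline of the strategy and organization of the paper}

Section~\ref{sec:comult} constructs the subgroups $\Sigma_\pm$. Section~\ref{sec:commutation} proves the commutation theorem and Theorem~\ref{thm:criterion}. The geometry of buildings is in Section~\ref{sec:buildings}. Section~\ref{sec:localization} proves localization and deduces the remaining results.

Several ideas come from earlier work. Playing two commuting actions against a boundary is Ozawa's solidity argument \cite{Oz04}, in the forms developed by Ozawa and Popa \cite{OP04} and by Sako \cite{Sa09}. Subgroups of the unknown group were recovered from $\Delta$ for products in \cite{CdSS16,DHI19}. The use of conjugation invariant measures goes back to measure equivalence rigidity \cite{Fu99,BFS13}. The coaction of Section~\ref{sec:commutation} is modeled on the adjoint coaction of a Galois object \cite{DC11}, and Proposition~\ref{prop:finite} on the transversal buildings of Caprace and L\'ecureux \cite{CL11}. Operator-valued boundary measures, and an invariant partition into finite dimensional subspaces, also appear in \cite{OAI26}. No result of \cite{OAI26} is used here.

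\section{Irreducible lattices and the comultiplication}\label{sec:comult}

In this section and the next, we keep the setting of Section~\ref{sec:intro-criterion} and assume (A) and (B).

\subsection{Preliminaries}

The group $B_\eps$ is commensurated by $\Gamma$. A subset of $\Gamma$ is $\eps$-bounded exactly when finitely many left cosets of $B_\eps$ cover it, and a subset that is bounded for both signs is finite. The group $B_\eps$ embeds as a lattice in $G_{-\eps}$, so it is nonamenable. By (A), $G_\eps$ has no nontrivial amenable closed normal subgroup.

\begin{lemma}\label{lem:icc}
Let $B<B_\eps$ have finite index. Then $\delta_e$ is the only probability measure on $G_{-\eps}$ that is invariant under conjugation by $p_{-\eps}(B)$. In particular, every $g\in\Gamma\setminus\{e\}$ has infinitely many $B$-conjugates, and $\rL(B)'\cap\rL(\Gamma)=\C1$.
\end{lemma}

\begin{proof}
Average the conjugates of such a measure over $G_{-\eps}/p_{-\eps}(B)$ and apply (B). For the second assertion, consider the uniform measure on a finite $B$-conjugacy class and use that $p_{-\eps}$ is injective.
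\end{proof}

Thus $M=\rL(\Gamma)=\rL(\Lambda)$ is a factor, with trace $\tau$. Hence $\Lambda$ is icc and $\Delta(M)'\cap(M\ovt M)=\C1$. We let $M$ act on $H=\rL^2(M)$ from the left, and we put
\[
\rho_gx=xu_g^*,\qquad\alpha_g=\Ad\rho_g,\qquad\widehat x(\lambda)=\tau(v_\lambda^*x).
\]
The commutant of $M$ is $M'=\rho(\Gamma)''$.

If $F$ is a union of $n$ left cosets $\gamma B_\eps$, then $P_Fx=\sum_\gamma u_\gamma\mathrm E_{\rL(B_\eps)}(u_\gamma^*x)$ has operator norm at most $n\|x\|$. Therefore
\[
\|xy-(P_Fx)(P_{F'}y)\|_2\leq\|x-P_Fx\|_2\|y\|+n\|x\|\,\|y-P_{F'}y\|_2,
\]
and the same holds in $M\ovt M$. So $\eps$-tight sets are stable under products. They are also stable under sums and adjoints, and finite sets are $\eps$-tight.

A subset $\Xi\subset\Lambda$ is $\eps$-localized exactly when $\{v_\lambda\mid\lambda\in\Xi\}$ is $\eps$-tight. If $\Xi$ is localized for both signs, then it is finite, because it is an orthonormal family lying close to $\ell^2(F)$ for a finite set $F$.

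\subsection{Observables}

Let $I$ be a countable $\Gamma$-set. Consider the bounded families $E=(E_i)_{i\in I}$ in $M\ovt\rB(H)$ such that $(1\otimes\rho_g)E_i(1\otimes\rho_g)^*=E_{gi}$. They form a von Neumann algebra. It is the direct sum, over the orbits $\Gamma i$, of the algebras $M\ovt\langle M,e_{\Gamma_i}\rangle$, where $\langle M,e_{\Gamma_i}\rangle=\rho(\Gamma_i)'$ is the basic construction. Its canonical trace is $\Tr(E)=\sum_i\langle E_i1,1\rangle$, and $\cU(M\ovt M)$ acts on it by inner automorphisms.

We call $E$ an \emph{observable on $I$} if all $E_i\geq0$ and $|E|:=\sum_iE_i\leq1$. Then $|E|\in M\ovt M$ and $\Tr(E^2)\leq\Tr(E)\leq1$. We call $E$ \emph{normalized} if $|E|=1$. For a subgroup $\Sigma<\cU(M)$, we say that $E$ is \emph{$\Sigma$-invariant} if every $E_i$ commutes with $\Delta(\Sigma)$.

\begin{lemma}\label{lem:tight}
For a subgroup $\Sigma<\cU(M)$, the following are equivalent:
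\begin{enumerate}[$(\rm i)$]
\item $\Sigma$ is $\eps$-localized;
\item there is a normalized $\Sigma$-invariant observable on $\Gamma/B_\eps$;
\item the image under $\Delta$ of the unit ball of $\Sigma''$ is $\eps$-tight.
\end{enumerate}
\end{lemma}

\begin{proof}
(i)$\Rightarrow$(ii). The projections $Q_{gB_\eps}=P_{B_\eps g^{-1}}$ form a normalized observable $Q$. Let $E$ be the element of least norm in the closed convex hull of $\{\Delta(x)^*Q\Delta(x)\mid x\in\Sigma\}$ in $\rL^2(\Tr)$. It is a $\Sigma$-invariant observable. Given $t>0$, tightness provides a finite set $C\subset\Gamma/B_\eps$ such that the continuous functional $E'\mapsto\sum_{i\in C}\langle E'_i1,1\rangle$ is at least $1-t$ on the hull. Hence $|E|=1$.

(ii)$\Rightarrow$(iii). Let $y=\Delta(x)$ with $x$ in the unit ball of $\Sigma''$, and view $y$ as a vector of $H\otimes H$. Then $y=\sum_iyE_i1=\sum_iE_iy$, and the series converges uniformly in $x$. Fix $i$, and let $F$ be a finite union of left cosets of $\Gamma_i$. Computing in $M\ovt\langle M,e_{\Gamma_i}\rangle$, we get
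\[
\|(1-P_F)E_iy\|_2\leq\|(1-P_F)E_i\|_{2,\Tr},
\]
which tends to $0$ as $F$ increases to $\Gamma$. This proves (iii). The implication (iii)$\Rightarrow$(i) is clear.
\end{proof}

\begin{lemma}\label{lem:no-invariant}
If all orbits of $\Gamma$ in $I$ are infinite, then every observable on $I$ that commutes with $\Delta(M)$ is zero. In particular, neither $\Gamma$ nor $\Lambda$ is $\eps$-localized.
\end{lemma}

\begin{proof}
The slice $T_i=(\tau\otimes\mathrm{id})(E_i)$ commutes with every $v_\lambda$, so it lies in $M'$. The vector $1$ is tracial for $M'$. Hence the summable function $i\mapsto\langle T_i1,1\rangle$ is constant on orbits, and it vanishes. The last assertion follows from Lemma~\ref{lem:tight}.
\end{proof}

\begin{lemma}\label{lem:support}
Let $\eps,\eps'\in\{+,-\}$ and suppose that $B_{\eps'}$ is $\eps$-localized. Let $F$ be a finite union of left cosets of $B_{\eps'}$, and let $t>0$.
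\begin{enumerate}[$(\rm i)$]
\item There is an $\eps$-localized set $\Xi\subset\Lambda$ such that $\sum_{\lambda\notin\Xi}|\widehat x(\lambda)|^2\leq t$ for all $x=P_Fy$ with $y\in M$ and $\|y\|\leq1$.
\item The set $\{\lambda\in\Lambda\mid\|P_Fv_\lambda\|_2\geq t\}$ is $\eps$-localized.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:tight}, the elements $\Delta(x)$ with $x$ as in (i) form an $\eps$-tight set. So there are $\eps$-bounded sets $F_k$, $k\geq1$, such that for all these $x$,
\[
\sum_\lambda|\widehat x(\lambda)|^2\,\|v_\lambda-P_{F_k}v_\lambda\|_2^2=\|\Delta(x)-P_{F_k}\Delta(x)\|_2^2\leq4^{-k}t.
\]
The set $\Xi$ of all $\lambda$ with $\|v_\lambda-P_{F_k}v_\lambda\|_2^2\leq2^{-k}$ for every $k$ satisfies (i). For (ii), note that $x=P_Fv_\lambda$ has $\widehat x(\lambda)=\|P_Fv_\lambda\|_2^2$, and apply (i) with $t^4/2$ in place of $t$.
\end{proof}

\subsection{Commensurated subgroups of the unknown group}

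\begin{proposition}\label{prop:subgroup}
Suppose that $B_\eps$ is $\eps$-localized. Then $\Lambda$ has an $\eps$-localized subgroup $\Sigma$ such that every $\eps$-localized subset of $\Lambda$ is covered by finitely many left cosets of $\Sigma$. Every such $\Sigma$ is commensurated by $\Lambda$ and nonamenable.
\end{proposition}

\begin{proof}
We drop the sign. Put $\cL=\rL^2(\langle M,e_B\rangle,\Tr)$, and let $\Lambda$ act on $\cL$ by conjugation. Call a vector \emph{almost periodic} if its orbit under every localized subset of $\Lambda$ is relatively compact. These vectors form a closed $\Lambda$-invariant subspace $\cL_0$.

\smallskip
\emph{Step 1. For $T\in\cL$ and $t>0$, the set $\{\lambda\mid|\langle v_\lambda Tv_\lambda^*,T\rangle|\geq t\}$ is localized.}
Approximate $T$ by a linear combination of elements $u_ge_Bu_h$, and observe that
\[
|\langle v_\lambda u_ge_Bu_hv_\lambda^*,u_{g'}e_Bu_{h'}\rangle|\leq\|\mathrm E_{\rL(B)}(u_{g'}^*v_\lambda u_g)\|_2=\|P_{g'Bg^{-1}}v_\lambda\|_2 .
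\]
Lemma~\ref{lem:support}(ii) gives the claim.

\smallskip
\emph{Step 2. $\cL_0\neq0$.}
Lemma~\ref{lem:tight} provides a unit vector $\eta\in H\otimes\cL$ that commutes with $\Delta(\rL(B))$. Since $\rL(B)'\cap M=\C1$, we have $\|\Delta(x)\eta\|=\|x\|_2$ for $x\in M$. Write $\eta=\sum_{\nu\in\Lambda}v_\nu\otimes\eta_\nu v_\nu$ with $\eta_\nu\in\cL$. For a projection $p$ on $\cL$, define $\tilde p(v_\nu\otimes\zeta v_\nu)=v_\nu\otimes(p\zeta)v_\nu$. Then $\tilde p$ commutes with right multiplication by $\Delta(M)$, and
\begin{equation}\label{eq:ap}
\|(1-\tilde p)\Delta(v_\lambda)\eta\|^2=\sum_\nu\|(1-p)(v_\lambda\eta_\nu v_\lambda^*)\|^2 .
\end{equation}
Let $\Xi\subset\Lambda$ be localized and let $t>0$. There are $\gamma_1,\dots,\gamma_n\in\Gamma$ such that every $v_\lambda$, $\lambda\in\Xi$, is within $t$ in $\|\cdot\|_2$ of a sum $\sum_ju_{\gamma_j}y_j$, with contractions $y_j\in\rL(B)$. Then $\Delta(v_\lambda)\eta$ is within $t$ of $\sum_j\Delta(u_{\gamma_j})\eta\Delta(y_j)$. Choose $p$ of finite rank with $\|(1-\tilde p)\Delta(u_{\gamma_j})\eta\|\leq t/n$ for all $j$. Then \eqref{eq:ap} is at most $4t^2$ for all $\lambda\in\Xi$. So every $\eta_\nu$ lies in $\cL_0$.

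\smallskip
\emph{Step 3. A locally compact completion.}
Let $\mathscr K$ be the set of elements of $\Lambda$ that have finitely many conjugates under each localized set. Let $\widehat\Lambda$ be the closure of the image of $\Lambda$ in the unitary group of $\cL_0\oplus\ell^2(\mathscr K)$. Localized sets have relatively compact image in $\widehat\Lambda$. By Steps 1 and 2, some neighborhood of the identity has localized preimage. Hence $\widehat\Lambda$ is locally compact.

By the Gleason--Yamabe theorem \cite{Ta14}, there are an open subgroup $O<\widehat\Lambda$ and a compact normal subgroup $C\lhd O$ with $O/C$ connected. As $\widehat\Lambda$ acts continuously on the discrete set $\mathscr K$, the groups $O$ and $C$ have the same orbits in $\mathscr K$. Let $\Lambda_1<\Lambda$ be the preimage of $O$. Every localized set is covered by finitely many left cosets of $\Lambda_1$. By Lemma~\ref{lem:support}(i) and Popa's intertwining criterion \cite[Theorem~2.1]{Po06}, we have $\rL(B)\prec_M\rL(\Lambda_1)$. Passing to relative commutants \cite[Lemma~3.5]{Va08} gives $\rL(\Lambda_1)'\cap M\prec_M\C1$. Thus $\rL(\Lambda_1)'\cap M$ has a minimal projection $q$.

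\smallskip
\emph{Step 4. An atomic algebra.}
Multiplication by $q$ preserves $\cL_0$. Let $\cV$ be the space of $C$-fixed vectors in $q\cL_0q$. It is $\Lambda_1$-invariant.

We check that $\cV\neq0$. The space $\cL_0$ is stable under adjoints and positive parts, so it contains some $T\geq0$ with $T\neq0$. The supremum of the supports of the $\Lambda$-conjugates of $T$ lies in $M'\cap\rho(B)'=\C1$. Replacing $T$ by a conjugate, we may therefore assume that $qTq\neq0$. The average of $qTq$ over $C$ is a nonzero element of $\cV$.

Let $\cT=\sum_{g\in\Gamma/B}\alpha_g$ be the operator-valued weight from $\langle M,e_B\rangle$ to $M$, so that $\tau\circ\cT=\Tr$. For $T,T'\in\cL$, the element $y=\cT(T^*T')\in\rL^1(M)$ depends continuously and $\Lambda$-equivariantly on $(T,T')$. Suppose that $T,T'\in\cV$. The conjugates of $y$ under a localized set are then relatively compact in $\rL^1(M)$, so their Fourier coefficients vanish uniformly at infinity. Hence $\widehat y$ is supported on $\mathscr K$. The function $\widehat y$ is $C$-invariant, hence $O$-invariant, so $y$ commutes with $\Lambda_1$. By minimality of $q$,
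\begin{equation}\label{eq:scalar}
\cT(T^*T')=\tau(q)^{-1}\Tr(T^*T')\,q\qquad(T,T'\in\cV).
\end{equation}

Since $T^*T\leq\cT(T^*T)$, it follows that $\|T\|\leq\tau(q)^{-1/2}\|T\|_{2,\Tr}$ on $\cV$. Multiplication is $\rL^2$-continuous on norm bounded sets, so $\cV$ is a $*$-algebra. It is the $\rL^2$-space of a semifinite von Neumann algebra whose nonzero projections have trace at least $\tau(q)$. That algebra is a direct sum of type I factors.

These factors are finite dimensional. Indeed, let $(e_{ij})_{i,j\leq n}$ be matrix units in $\cV$. The matrix $[e_{ij}]$ is positive and has norm $n$. The map $\cT-\mathrm{id}$ is completely positive, so $[e_{ij}]\leq[\cT(e_{ij})]$. By \eqref{eq:scalar}, this gives $n\leq\Tr(e_{11})/\tau(q)$.

Let $z\in\cV$ be the unit of one of the factors, and let $\Sigma$ be its stabilizer in $\Lambda$. By Step 1, $\Sigma$ is localized. The $\Lambda_1$-conjugates of $z$ are equal or orthogonal to $z$. So $\Sigma$ contains the preimage of a neighborhood of the identity in $\widehat\Lambda$, and it has the covering property.

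Finally, let $\Sigma$ be any subgroup as in the statement. Its conjugates are localized, so it is commensurated. As in Step 3, we have $\rL(B)\prec_M\rL(\Sigma)$. Since $B$ is nonamenable, so is $\Sigma$.
\end{proof}

For a subgroup $\Sigma<\Lambda$, the commutant $\rL(\Sigma)'\subset\rB(H)$ carries the semifinite trace
\[
\Tr_\Sigma(T)=\sum_{\lambda\in\Sigma\backslash\Lambda}\langle Tv_\lambda,v_\lambda\rangle .
\]

\begin{lemma}\label{lem:partition}
Let $\Sigma$ be as in Proposition~\ref{prop:subgroup}. There is a positive operator $a\in\rB(H)$ that commutes with $\Sigma$ and with $\rho(B_\eps)$ and satisfies $\sum_{\lambda\in\Lambda/\Sigma}v_\lambda av_\lambda^*=1$. In particular, $\Tr_\Sigma(a)=1$.
\end{lemma}

\begin{proof}
Let $e_\Sigma$ be the projection onto $\ell^2(\Sigma)$. For $g\in B_\eps$ and a finite set $C\subset\Lambda/\Sigma$, we have
\[
\sum_{\lambda\in C}\langle v_\lambda\alpha_g(e_\Sigma)v_\lambda^*1,1\rangle=\sum_{\lambda\in C\Sigma}|\widehat{u_g}(\lambda)|^2 .
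\]
By Lemma~\ref{lem:support}(i), this tends to $1$ as $C$ grows, uniformly in $g$. As in the proof of Lemma~\ref{lem:tight}, take for $a$ the element of least norm in the closed convex hull of $\{\alpha_g(e_\Sigma)\mid g\in B_\eps\}$ in $\rL^2(\Tr_\Sigma)$.
\end{proof}

\section{The commutation theorem}\label{sec:commutation}

Throughout this section we assume the hypotheses of Theorem~\ref{thm:criterion}. Let $\Sigma_\pm<\Lambda$ be given by Proposition~\ref{prop:subgroup}. Put
\[
N=\{\nu\in\Lambda\mid\nu\text{ has finitely many }\Sigma_-\text{-conjugates}\},\qquad D=\rL(N).
\]
The subgroup $N$ is normal because $\Sigma_-$ is commensurated. It is $(+)$-localized by hypothesis (ii). We replace $\Sigma_+$ by $N\Sigma_+$, and so assume that $N\subset\Sigma_+$. Let $a_\pm$ be the operators that Lemma~\ref{lem:partition} attaches to $\Sigma_\pm$.

We write $G=G_-$ and regard $\Gamma$ as a dense subgroup of $G$. An operator from $H$ to $H$, or from $H$ to a tensor product $H_0\otimes H$, is called \emph{smooth} if it intertwines the actions on $H$ of some finite index subgroup of $\Sigma_-$. Smoothness is preserved under conjugation by $\Lambda$. The unitaries $v_\nu$, $\nu\in N$, are smooth, and every smooth element of $M$ lies in $D$.

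Let $\fB\subset\rB(H)$ be the $*$-algebra of smooth operators that commute with $\rho(\Gamma\cap K)$ for some compact open subgroup $K<G$. It contains $a_-$ and is normalized by $\Lambda$ and by $\rho(\Gamma)$. Our aim is to show that $a_+$ commutes with $\fB$.

\subsection{A coaction of the negative completion}

For a unitary representation $(\pi,H_\pi)$ of $G$, let $\fF(\pi)$ be the space of smooth bounded operators $V:H\to H_\pi\otimes H$ such that
\[
V\rho_g=(\pi(g)\otimes\rho_g)V\qquad(g\in\Gamma).
\]
If $V,V'\in\fF(\pi)$, then $V^*V'\in D$. If $\pi=\ell^2(G/K)$ with $K$ compact open, the elements of $\fF(\pi)$ are the operators
\[
V_b\,\xi=\sum_{g\in\Gamma/(\Gamma\cap K)}\delta_{gK}\otimes\alpha_g(b)\xi,
\]
where $b$ is smooth, commutes with $\rho(\Gamma\cap K)$, and $\sum_g\alpha_g(b^*b)$ is bounded. Call $\pi$ \emph{full} if the ranges of the elements of $\fF(\pi)$ span a dense subspace of $H_\pi\otimes H$.

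\begin{proposition}\label{prop:full}
Every subrepresentation of a multiple of the regular representation of $G$ is full.
\end{proposition}

\begin{proof}
For any $\pi$, let $p$ be the projection onto the closed span of the ranges. It commutes with $1\otimes v_\lambda$ and with $\pi(g)\otimes\rho_g$. So it has a Fourier expansion $p=\sum_{h\in\Gamma}p_h\otimes\rho_h$, with $p_{ghg^{-1}}=\pi(g)p_h\pi(g)^*$. If $\xi\in H_\pi$ is fixed by a compact open subgroup $K$, the square summable function $h\mapsto\|p_h\xi\|$ is invariant under conjugation by $\Gamma\cap K$. By Lemma~\ref{lem:icc}, it vanishes outside $e$. Such vectors $\xi$ are dense. Thus $p=p_e\otimes1$, and $p_e$ is the projection onto a subrepresentation $\pi^0\subset\pi$.

If $A:\pi\to\pi'$ is an intertwiner, then $(A\otimes1)\fF(\pi)\subset\fF(\pi')$, so $A$ maps $\pi^0$ into $(\pi')^0$. If $V\in\fF(\pi)$ and $V'\in\fF(\pi')$, then $(1\otimes V')V\in\fF(\pi\otimes\pi')$, so $\pi^0\otimes(\pi')^0\subset(\pi\otimes\pi')^0$. In particular $\pi^0$ is full, and fullness passes to subrepresentations, direct sums and tensor products.

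Now take $\pi=\ell^2(G/K_-)$. Let $E$ be a normalized $\Sigma_-$-invariant observable on $\Gamma/B_-$. Then $b=(\tau\otimes\mathrm{id})(E_{B_-})$ defines a nonzero element $V_b\in\fF(\pi)$, so $\pi^0\neq0$. Pointwise multiplication is a bounded intertwiner $\pi\otimes\pi\to\pi$. Hence $\pi^0$ is a closed $G$-invariant subalgebra of $\ell^2(G/K_-)$.

Let $f\in\pi^0$ be nonzero, scaled so that $1$ is a value of maximal modulus. The Ces\`aro means of the powers of $f$ converge in $\ell^2$ to the indicator function of $\{f=1\}$. So there is a minimal nonempty finite set $C$ with $1_C\in\pi^0$. The translates of $C$ are equal or disjoint, so their indicator functions span a copy of $\ell^2(G/K_1)$, where $K_1$ is the compact open stabilizer of $C$. This representation is full.

Its tensor powers contain $\ell^2(G/K)$ for every finite intersection $K$ of conjugates of $K_1$. These $K$ form a neighborhood basis of $e$, because $G$ has no nontrivial compact normal subgroup. The corresponding subspaces have dense union in $\rL^2(G)$, which is therefore full.
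\end{proof}

Let $\pi$ be full and let $T$ belong to the commutant $D'\subset\rB(H)$. Since $T$ commutes with all $V^*V'$, there is a unique bounded operator $\beta_\pi(T)$ on $H_\pi\otimes H$ such that
\[
\beta_\pi(T)V=VT\qquad(V\in\fF(\pi)).
\]
The map $\beta_\pi$ is a normal unital $*$-homomorphism. Testing on the ranges of the operators $V$ gives the following identities, for $g\in\Gamma$, $\lambda\in\Lambda$ and an intertwiner $A:\pi\to\pi'$:
\begin{gather}
\beta_\pi(\rho_g)=\pi(g)\otimes\rho_g,\qquad
\beta_\pi(v_\lambda Tv_\lambda^*)=(1\otimes v_\lambda)\beta_\pi(T)(1\otimes v_\lambda^*),\label{eq:beta1}\\
(A\otimes1)\beta_\pi(T)=\beta_{\pi'}(T)(A\otimes1),\qquad
\beta_{\pi\otimes\pi'}=(\mathrm{id}\otimes\beta_{\pi'})\circ\beta_\pi .\label{eq:beta2}
\end{gather}
The last formula makes sense because $\beta_\pi(T)\in\rB(H_\pi)\ovt D'$ by \eqref{eq:beta1}.

Let $\beta$ be the map attached to the regular representation. By \eqref{eq:beta2}, it takes values in $\rL(G)\ovt D'$. For $\phi$ in the Fourier algebra $\mathrm A(G)=\rL(G)_*$, put $m_\phi=(\phi\otimes\mathrm{id})\circ\beta$. If $\phi$ is a coefficient of a representation $\pi$ as in Proposition~\ref{prop:full}, then \eqref{eq:beta2} shows that $m_\phi$ is the corresponding slice of $\beta_\pi$. Consequently
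\begin{equation}\label{eq:mult}
m_{\phi\psi}=m_\phi\circ m_\psi,\qquad m_\phi\circ\alpha_g=\alpha_g\circ m_{\phi\circ\Ad g}\quad(g\in\Gamma).
\end{equation}
By \eqref{eq:beta1}, each $m_\phi$ preserves the algebra $\rL(\Sigma_+)'$, which is contained in $D'$.

For a left coset $x$ of a compact open subgroup $K$, write $T_x=m_{1_x}(T)$. Equivalently, with $\pi=\ell^2(G/K)$,
\begin{equation}\label{eq:components}
\beta_\pi(T)(\delta_K\otimes\eta)=\sum_{x\in G/K}\delta_x\otimes T_x\eta\qquad(\eta\in H).
\end{equation}

\subsection{A Parseval identity and commutation}

On $\rL(\Sigma_+)'$ we use the norm $\|T\|_2=\Tr_{\Sigma_+}(T^*T)^{1/2}$.

\begin{lemma}\label{lem:parseval}
For every $T\in\rL(\Sigma_+)'$ and every compact open subgroup $K<G$,
\[
\sum_{x\in G/K}\|T_x\|_2^2=\|T\|_2^2 .
\]
\end{lemma}

\begin{proof}
Put $\pi=\ell^2(G/K)$, and let $\Tr$ be the canonical trace of $\langle M,e_{\Gamma\cap K}\rangle$. For $\xi,\eta\in H$, define
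\[
Z(\xi,\eta)=\sup\bigl\{|\langle b\xi,\eta\rangle|^2\bigm| b\in\langle M,e_{\Gamma\cap K}\rangle\text{ smooth},\ \Tr(b^*b)\leq1\bigr\}.
\]
The set of such $b$ is stable under adjoints, under conjugation by $\Lambda$ and under multiplication by $N$. Hence, for $\lambda\in\Lambda$ and $\nu\in N$,
\begin{equation}\label{eq:Z}
Z(\xi,\eta)=Z(\eta,\xi)=Z(v_\lambda\xi,v_\lambda\eta)=Z(v_\nu\xi,\eta).
\end{equation}
The supremum does not change if we also require $V_b$ to be bounded. Indeed, we may multiply $b$ on the right by spectral projections of $\sum_g\alpha_g(b^*b)\in\rL^1(M)$, and these are smooth.

For $\lambda\in\Lambda/N$, let $e_\lambda\in D'$ be the projection onto $\ell^2(N\lambda)$. Since $V_bv_\nu=V_{bv_\nu}$ for $\nu\in N$, the range of $\beta_\pi(e_\lambda)$ is the closure of the space of vectors $V_bv_\lambda$. Moreover $\|V_bv_\lambda\|^2=\Tr(b^*b)$, and
\[
\langle\beta_\pi(T)(\delta_K\otimes\eta),V_bv_\lambda\rangle=\langle\delta_K\otimes\eta,V_bT^*v_\lambda\rangle=\langle\eta,bT^*v_\lambda\rangle .
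\]
Therefore $\|\beta_\pi(e_\lambda)\beta_\pi(T)(\delta_K\otimes\eta)\|^2=Z(T^*v_\lambda,\eta)$. Summing over $\lambda$ and using \eqref{eq:components}, we obtain
\begin{equation}\label{eq:sumZ}
\sum_{x\in G/K}\|T_x\eta\|^2=\sum_{\lambda\in\Lambda/N}Z(T^*v_\lambda,\eta).
\end{equation}
For $T=1$, this says that $\sum_{\lambda\in\Lambda/N}Z(v_\lambda,\eta)=\|\eta\|^2$.

By \eqref{eq:Z}, the function $f(\lambda,\lambda')=Z(T^*v_\lambda,v_{\lambda'})$ is defined on $(\Lambda/N)^2$ and is invariant under the diagonal action of $\Sigma_+/N$. This action is free on each coordinate. We may thus sum $f$ over the orbits in two ways:
\begin{align*}
\sum_x\|T_x\|_2^2
&=\sum_{\lambda'\in\Sigma_+\backslash\Lambda}\ \sum_{\lambda\in\Lambda/N}f(\lambda,\lambda')
=\sum_{\lambda\in\Sigma_+\backslash\Lambda}\ \sum_{\lambda'\in\Lambda/N}f(\lambda,\lambda')\\
&=\sum_{\lambda\in\Sigma_+\backslash\Lambda}\|T^*v_\lambda\|^2=\|T\|_2^2 .\qedhere
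\end{align*}
\end{proof}

\begin{theorem}\label{thm:commutation}
The operator $a_+$ commutes with $\fB$. Moreover, $M'\cap\fB'=\C1$.
\end{theorem}

\begin{proof}
Write $a=a_+$, so that $\|a\|_2\leq1$. For every left coset $x$ of a compact open subgroup of $G$, put $\kappa(x)=\|a_x\|_2^2$. Suppose that $y$ is such a coset and is a union of left cosets of $K$. By \eqref{eq:mult}, for $x\in G/K$ we have $(a_y)_x=a_x$ if $x\subset y$, and $(a_y)_x=0$ otherwise. Lemma~\ref{lem:parseval}, applied to $a_y$, gives $\kappa(y)=\sum_{x\subset y}\kappa(x)$. Hence $\kappa$ extends to a Borel measure on $G$, of total mass $\|a\|_2^2$.

Let $g\in B_+$. Then $\alpha_g(a)=a$, so \eqref{eq:mult} gives $a_{gxg^{-1}}=\alpha_g(a_x)$. Since $\rho_g\in\rL(\Sigma_+)'$, the map $\alpha_g$ preserves $\|\cdot\|_2$. Thus $\kappa$ is invariant under conjugation by $B_+$. By Lemma~\ref{lem:icc}, $\kappa$ is concentrated at $e$.

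Fix $K$ and put $\pi=\ell^2(G/K)$. We have shown that $a_x=0$ for all $x\in G/K$ other than $K$. Lemma~\ref{lem:parseval}, applied to $a-a_K$, gives $a_K=a$. So $\beta_\pi(a)(\delta_K\otimes\eta)=\delta_K\otimes a\eta$. As $a$ is self-adjoint, the $\delta_K$-component of the identity $\beta_\pi(a)V_b=V_ba$ reads $ab=ba$, for every $V_b\in\fF(\pi)$.

Now let $b'$ be any smooth operator that commutes with $\rho(\Gamma\cap K)$. If $V_b\in\fF(\pi)$, then $V_{b'b}\in\fF(\pi)$, and so $(ab'-b'a)b=0$. By fullness, the ranges of these $b$ span a dense subspace of $H$. Hence $ab'=b'a$.

Finally, let $c=\sum_gc_g\rho_g\in M'\cap\fB'$, and take $\pi=\ell^2(G/K_-)$. Then $(1\otimes c)V_b=V_bc$ for all $V_b\in\fF(\pi)$, that is, $\beta_\pi(c)=1\otimes c$. By \eqref{eq:beta1}, $c_g\pi(g)=c_g1$ for every $g$. Since $\pi$ is faithful, $c$ is a scalar.
\end{proof}

\subsection{Recovering the group}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
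Let $\cN$ be the von Neumann algebra generated by the conjugates of $a=a_+$ under $\Lambda$ and $\rho(\Gamma)$. The group $\Gamma\times\Lambda$ acts on $\cN$ by conjugation, and only the scalars are fixed. By Theorem~\ref{thm:commutation}, $\cN$ commutes with $\fB$.

\smallskip
\emph{The algebra $\cN$ is atomic.}
By Lemma~\ref{lem:partition}, some conjugate $b=v_{\lambda_0}a_-v_{\lambda_0}^*\in\fB$ satisfies $ab\neq0$. The group $\Sigma_+\cap\lambda_0\Sigma_-\lambda_0^{-1}$ is localized for both signs, so its order $n$ is finite. We have $\sum_{\nu\in\Sigma_+}v_\nu^*bv_\nu\leq n$. The usual trace of $ab=a^{1/2}ba^{1/2}$ on $H$ is therefore
\[
\sum_{\lambda\in\Sigma_+\backslash\Lambda}\ \sum_{\nu\in\Sigma_+}\langle v_\nu^*bv_\nu a^{1/2}v_\lambda,a^{1/2}v_\lambda\rangle\leq n\Tr_{\Sigma_+}(a)=n .
\]
So there are spectral projections $p\in\cN$ of $a$ and $q\in\cN'$ of $b$ such that $pq$ is nonzero and has finite rank. Then $p\cN p$ has a nonzero finite dimensional normal representation, and $\cN$ has a minimal projection. The supremum of all minimal projections is fixed by $\Gamma\times\Lambda$, so it equals $1$. Hence $\cN$ is a direct sum of type I factors, and $\Gamma\times\Lambda$ is transitive on the set $\mathscr Z$ of their units.

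\smallskip
\emph{Each of $\Gamma$ and $\Lambda$ is transitive on $\mathscr Z$.}
The sums of the $\Gamma$-orbits in $\mathscr Z$ are orthogonal projections in $M$, and $\Lambda$ permutes them transitively. They have equal traces, so they are finite in number. Each of them then commutes with a finite index subgroup of the icc group $\Lambda$, and is a scalar. The argument for $\Lambda$ is symmetric. As the two actions commute, all points of $\mathscr Z$ have the same stabilizer $\Gamma_0\lhd\Gamma$.

\smallskip
\emph{The action of $\Gamma$ on $\cN$ is faithful.}
Suppose that its kernel $\Gamma_1$ is nontrivial. By (A), $\Gamma=\Gamma_1B_+$. Then $a$ commutes with $\rho(\Gamma)$, so $a\in M$. Applying $\tau$ to the identity of Lemma~\ref{lem:partition}, we find that $\Sigma_+$ has finite index in $\Lambda$. Thus $\Lambda$ is $(+)$-localized, which contradicts Lemma~\ref{lem:no-invariant}.

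\smallskip
\emph{The group $\Gamma_0$ is trivial.}
For $g\in\Gamma_0$, the automorphism $\alpha_g|_\cN$ is implemented by some $w_g\in\cU(\cN)$, unique up to the center. The unitary $v_\lambda w_gv_\lambda^*$ implements the same automorphism. Hence, for $g,h\in\Gamma_0$, the commutator $w_gw_hw_g^*w_h^*$ commutes with $\Lambda$. It lies in $M'\cap\fB'=\C1$. By faithfulness, $g$ and $h$ commute. The closure of $p_+(\Gamma_0)$ is then an abelian normal subgroup of $G_+$, so $\Gamma_0=\{e\}$.

\smallskip
Fix $z\in\mathscr Z$. We now know that $\sum_{g\in\Gamma}\rho_gz\rho_g^*=1$. Evaluating at the vector $1$ gives $\sum_g\langle zu_g,u_g\rangle=1$, so $z$ has rank one. Let $w$ be a unit vector in its range. The vectors $wu_g$ are orthonormal, which means that $w^*w=1$ in $\rL^1(M)$. Thus $w\in\cU(M)$. Each $v_\lambda$ permutes the lines $\C wu_g$, so $v_\lambda w=\chi(\lambda)wu_{\varphi(\lambda)}$ with $\chi(\lambda)\in\mathbb T$ and $\varphi(\lambda)\in\Gamma$. The maps $\chi$ and $\varphi$ are homomorphisms. The map $\varphi$ is bijective because $(w^*v_\lambda w)_\lambda$ is an orthonormal basis of $H$.
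\end{proof}

\section{Buildings and twin building lattices}\label{sec:buildings}

Let $(X,G)$ be an admissible pair of type $(W,S)$, with Weyl distance $\delta$. We refer to \cite{AB08} for buildings. We use the complete system of apartments, and we identify $X$ with its Davis realization, a proper CAT(0) space with visual boundary $\partial X$. Chambers are identified with their barycenters, so that $\overline X=\Ch(X)\sqcup\partial X$ is compact. For $p\in X$, let $R(p)$ be the spherical residue of all chambers containing $p$.

We use the following standard facts.
\begin{itemize}
\item Residues, apartments and half-apartments are convex.
\item A chamber $c$ and a ray issuing from a point of $c$ lie in a common apartment.
\item The retraction onto an apartment $A$ centered at $c\in A$ maps geodesics issuing from $c$ to geodesics. So it maps a sequence that converges to $\xi\in\partial A$ to a sequence that converges to $\xi$.
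\item If $\xi\in\partial A$ is not in the boundary of a wall of $A$, then all chambers of $A$ close to $\xi$ lie on the same side of that wall.
\end{itemize}

\subsection{Residues and singular points}

For $J\subset S$, let $J^\infty$ be the union of the non-spherical irreducible components of $J$. Let $\widehat J\supset J$ be the union of $J^\infty$ and of the set of generators that commute with $J^\infty$. We need two results on Coxeter groups.
\begin{enumerate}
\item[(D)] The normalizer of $W_{J^\infty}$ is $W_{\widehat J}$, and $W_{J^\infty}$ is conjugate to no other standard parabolic subgroup. See \cite[Proposition~5.5]{De82}, \cite[\S3.1]{Kr09} and \cite[Lemma~2.1]{CM13}.
\item[(K)] If $W$ is infinite, irreducible and non-affine, and $w\in W$ lies in no proper parabolic subgroup, then $\langle w\rangle$ has finite index in the centralizer of $w$ \cite[Corollary~6.3.10]{Kr09}.
\end{enumerate}
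If $J\neq S$ is non-spherical, then $\widehat J\neq S$ by irreducibility.

Let $\cR$ be the countable set of proper residues of $X$. Chambers are the residues of rank $0$. Proper parabolic subgroups have infinite index in $W$ \cite{De82}, so all $G$-orbits in $\cR$ are infinite. For a non-spherical $R\in\cR$ of type $J$, let $\widehat R\in\cR$ be the residue of type $\widehat J$ that contains $R$. A point $\xi\in\partial X$ is \emph{singular} if $\xi\in\partial R$ for some $R\in\cR$, and \emph{regular} otherwise.

\begin{lemma}\label{lem:residues}
\leavevmode
\begin{enumerate}[$(\rm i)$]
\item Let $R,R'\in\cR$ be non-spherical of the same rank. Either the residue $\proj_R(R')$ has smaller rank, or $\widehat R=\widehat{R'}$.
\item There is a $G$-equivariant Borel map from the set of singular points to $\cR$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J$ and $J'$ be the types of $R$ and $R'$, and let $w$ be the shortest element of $\delta(R,R')$. The residue $\proj_R(R')$ has type $J\cap wJ'w^{-1}$ \cite[\S5.3]{AB08}. If its rank is $|J|$, then $J=wJ'w^{-1}$. By (D), $J^\infty=(J')^\infty$ and $w\in W_{\widehat J}$. This proves (i).

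Let $\xi$ be singular, and let $R$ and $R'$ have minimal rank among the residues whose boundary contains $\xi$. A ray toward $\xi$ stays at bounded distance from $R$ and from $R'$, hence from $\proj_R(R')$. By minimality and (i), $\widehat R=\widehat{R'}$. So $\xi\mapsto\widehat R$ is well defined and equivariant. It is Borel because the sets $\partial R$ are closed.
\end{proof}

\begin{lemma}\label{lem:walls}
Let $A$ be an apartment and let $\xi\in\partial A$ be regular. The walls of $A$ whose boundary contains $\xi$ have a common point.
\end{lemma}

\begin{proof}
Identify $A$ with the Davis complex of $W$, with base chamber $o$. The walls in question are those whose reflections fix $\xi$. If $W$ has rank $2$, there are none. So assume that $W$ is non-affine.

Suppose that there are infinitely many such reflections. Two of them, $r\neq r'$, agree modulo a torsion-free normal subgroup of finite index. Then $w=rr'$ has infinite order and fixes $\xi$. Choose $w_n\in W$ such that $w_no$ tends to $\xi$ at bounded distance from a ray. The displacement of $w$ is bounded along this ray, so $w_n^{-1}ww_n$ is constant along a subsequence. Hence $\xi$ is a limit point of an orbit of the centralizer of $w$.

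Suppose first that $w$ lies in no proper parabolic subgroup. By (K), $\xi$ is one of the two endpoints of an axis of $w$. The reflection $r$ conjugates $w$ to $w^{-1}$, so it exchanges these endpoints, a contradiction. Otherwise, after conjugation, the smallest parabolic subgroup containing $w$ is $W_J$ with $J\neq S$ non-spherical. The centralizer of $w$ normalizes $W_J$, hence $W_{J^\infty}$, so it lies in $W_{\widehat J}$ by (D). Then $\xi$ is singular, which is again a contradiction.

Thus the reflections fixing $\xi$ form a finite set, which is stable under conjugation by its own elements. By Dicman's lemma they generate a finite group, and this group fixes a point of $A$.
\end{proof}

\subsection{Regular points and the combinatorial compactification}

Let $X^c$ be the closure of $\Ch(X)$ in the compact space $\prod_RR$, where $R$ runs over the spherical residues and a chamber $y$ is sent to $(\proj_Ry)_R$. A point of $X^c$ is determined by its coordinates at panels. The space $X^c$ is a closed invariant subset of the combinatorial compactification of \cite{CL11}. By the main theorem of \cite{Le10}, the action $G\curvearrowright X^c$ is topologically amenable.

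For $\xi\in\partial X$, let $\Lim(\xi)\subset X^c$ be the nonempty set of limits of sequences of chambers that converge to $\xi$ in $\overline X$.

\begin{proposition}\label{prop:finite}
If $\xi$ is regular, then $\Lim(\xi)$ is finite. Consequently, there is a $G$-equivariant Borel map from the set of regular points to $\operatorname{Prob}(X^c)$.
\end{proposition}

\begin{proof}
Choose an apartment $A_0$ with $\xi\in\partial A_0$ and a point $p\in A_0$ as in Lemma~\ref{lem:walls}. Let $r$ be the ray from $p$ to $\xi$. We show that a point $z\in\Lim(\xi)$ is determined by its coordinate $c$ in the finite set $R(p)$.

Let $(y_n)$ be a sequence of chambers that converges to both $\xi$ and $z$, with $\proj_{R(p)}y_n=c$ for all $n$. Let $A$ be an apartment containing $c$ and $r$. There is an isomorphism $A_0\to A$ fixing $r$. So every wall of $A$ whose boundary contains $\xi$ passes through $p$. For integers $i\geq0$, put $x_i=\proj_{R(r(i))}c\in A$. These chambers depend only on $c$ and $r$. For a chamber $d$, consider two properties.
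\begin{enumerate}
\item[$(1_d)$] For all large $i$, and all $n$ large in terms of $i$, the chamber $x_i$ lies on a minimal gallery from $d$ to $y_n$.
\item[$(2_d)$] For each wall of the Coxeter complex of $W$, the chambers $\delta(d,x_i)$ and $\delta(d,y_n)$ lie on the same side for all large $i$ and $n$.
\end{enumerate}

We first take $d=c$. Fix $i$, and let $p_n$ be the point of $[p,y_n]$ at distance $i$ from $p$. Then $p_n\to r(i)$, so $R(p_n)\subset R(r(i))$ for large $n$. Work in an apartment containing $c$ and $y_n$. A wall separating $c$ from $\proj_{R(p_n)}c$ has $p_n$ strictly on the side opposite to $c$. By convexity, it separates $c$ from $y_n$. So $\proj_{R(p_n)}c$ lies on a minimal gallery from $c$ to $y_n$. By the gate property, so does $x_i$. This is $(1_c)$.

For $(2_c)$, identify $A$ with the Coxeter complex by $\delta(c,\cdot)$. Then $\delta(c,y_n)$ is the image of $y_n$ under the retraction centered at $c$. A wall through $p$ does not separate this image from $c$, because $\proj_{R(p)}y_n=c$. By $(1_c)$, it does not separate $x_i$ from $c$ either. Any other wall does not have $\xi$ in its boundary, and both sequences converge to $\xi$. This proves $(2_c)$.

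Now suppose that $(1_d)$ and $(2_d)$ hold, and let $\sigma$ be a panel containing $d$. By $(2_d)$, the projections of $x_i$ and $y_n$ on $\sigma$ are eventually both equal to $d$, or both different from $d$. In the second case they coincide by $(1_d)$. So for large $i$ and $n$, both are equal to the coordinate $d_0$ of $z$ at $\sigma$. For $d'\in\sigma$ and $y\in\{x_i,y_n\}$, we then have $\delta(d',y)=\delta(d',d_0)\delta(d_0,y)$, and the lengths add. It follows that $(1_{d'})$ and $(2_{d'})$ hold.

By induction along galleries, the coordinate of $z$ at every panel $\sigma$ is $\lim_i\proj_\sigma x_i$. Thus $|\Lim(\xi)|\leq|R(p)|$. The set $\{(\xi,z)\mid z\in\Lim(\xi)\}$ is closed. By the Lusin--Novikov theorem, the uniform measure on $\Lim(\xi)$ is a Borel function of the regular point $\xi$.
\end{proof}

\subsection{The ambient groups}

\begin{proposition}\label{prop:AB}
The group $G$, with the stabilizer of a chamber $o$ as compact open subgroup, satisfies {\rm(A)} and {\rm(B)}.
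\end{proposition}

\begin{proof}
We first show that a chamber-transitive subgroup of $G$ fixes no point $\xi\in\partial X$. Choose an apartment $A$ with $\xi\in\partial A$. A ray toward $\xi$ that starts inside a chamber of $A$ crosses some wall, and $\xi$ is not in the boundary of this wall. Let $\sigma$ be a panel on the wall, and let $c$ be the chamber of $\sigma\cap A$ on the side of $\xi$. Using the retraction centered at $c$, we see that $\proj_\sigma y=c$ for all chambers $y$ close to $\xi$. So an element that fixes $\xi$ and $\sigma$ also fixes $c$. On the other hand, in a chamber-transitive group the stabilizer of $\sigma$ is transitive on $\sigma$.

An amenable group acting on a proper CAT(0) space fixes a point at infinity or preserves a flat \cite{AdB98}. The cocompact group $G$ preserves no flat, since a thick building of infinite type has exponential growth. So $G$ is nonamenable. The rest of (A) is part of admissibility.

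Let $m$ be a conjugation invariant probability measure on $G$, and let $\xi\in\partial X$. Choose $g_n\in G$ such that $g_no$ tends to $\xi$ at bounded distance from a ray. If $h\xi\neq\xi$, then $d(g_no,hg_no)\to\infty$. But the law of $d(g_no,hg_no)=d(o,g_n^{-1}hg_no)$ under $m$ does not depend on $n$. Hence the support of $m$ fixes $\xi$. It therefore lies in the kernel of the action on $\partial X$. This closed normal subgroup is not chamber-transitive by the first paragraph, so it is trivial.
\end{proof}

\subsection{Twin building lattices}\label{sec:twin}

Consider a group with a twin root datum of type $(W,S)$. Assume that the root groups are finite, that the centralizer of the subgroup they generate is finite, and that \eqref{eq:growth} holds when $q$ is the least order of a root group. That centralizer is the kernel of the action on each half $X_\pm$ of the twin building. The quotient $\Gamma$ by this kernel is called a \emph{twin building lattice}. Split Kac--Moody groups over $\F_q$ satisfying \eqref{eq:growth} are examples.

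The buildings $X_\pm$ are thick and locally finite. The closure $G_\eps$ of $\Gamma$ in the automorphism group of $X_\eps$ is strongly transitive, and $\Gamma$ is a lattice in $G_+\times G_-$ with injective dense projections. See \cite[\S1]{CR09} and \cite[\S4]{HLB26}. In particular, the pairs $(X_\pm,G_\pm)$ are admissible when $W$ is as in Theorem~\ref{thm:KM}.

\section{Localization at infinity}\label{sec:localization}

Let $\Gamma<G_+\times G_-$ be as in Theorem~\ref{thm:buildings}. Fix chambers $o_\eps$ with stabilizers $K_\eps$, so that $\Gamma/B_\eps=\Ch(X_\eps)$. By Proposition~\ref{prop:AB}, the results of Section~\ref{sec:comult} apply. We fix an identification $M=\rL(\Gamma)=\rL(\Lambda)$ and write $\cR_\eps$ for the set of proper residues of $X_\eps$. In this section, $\Gamma$-equivariance of a map with values in $M\ovt\rB(H)$ always refers to the action $\Ad(1\otimes\rho_g)$.

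\subsection{Invariant measures and amenability}

The next lemma is a version of Ozawa's argument \cite{Oz04}.

\begin{lemma}\label{lem:amenable}
Let $\Sigma$ be a subgroup of $\Gamma$ or of $\Lambda$. Suppose that there is a $\Gamma$-equivariant ucp map $\Phi:\rC(X_+^c\times X_-^c)\to M\ovt\rB(H)$ whose range commutes with $\Delta(\Sigma)$. Then $\Sigma$ is amenable.
\end{lemma}

\begin{proof}
Consider the unitary $v_\lambda\otimes v_\nu\mapsto v_{\nu^{-1}\lambda}\otimes v_\nu$ of $H\otimes H$. It commutes with $M'\otimes1$ and conjugates $\Delta(x)$ to $1\otimes x$. So the von Neumann algebra $\mathscr D$ generated by $\Delta(\Sigma)$ and $M'\otimes1$ is the spatial tensor product $\rL(\Sigma)\ovt M'$. Both $1\otimes\rho(\Gamma)$ and the range of $\Phi$ lie in $\mathscr D'$.

The action of $\Gamma$ on $Y=X_+^c\times X_-^c$ is topologically amenable. Hence $\Gamma$ is exact, and the full crossed product $\rC(Y)\rtimes\Gamma$ is nuclear and equal to the reduced one \cite[Theorems~4.3.4 and~5.1.7]{BO08}. By equivariance, $\Phi$ extends to a ucp map $\rC(Y)\rtimes\Gamma\to\mathscr D'$ that sends $g$ to $1\otimes\rho_g$. By nuclearity, multiplication is contractive on $\mathscr D\otimes_{\min}\rC^*(1\otimes\rho(\Gamma))$. Put $\mathscr A=\rC^*(\rho(\Gamma))\otimes_{\min}\rC^*(\rho(\Gamma))$. We get
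\begin{equation}\label{eq:min}
\Bigl\|\sum_j\Delta(x_j)y_j\Bigr\|\leq\Bigl\|\sum_jx_j\otimes y_j\Bigr\|_{\min}
\qquad(x_j\in\rL(\Sigma),\ y_j\in\mathscr A).
\end{equation}

The $\rC^*$-algebra $\mathscr A$ is exact, hence locally reflexive \cite[Corollary~9.4.1]{BO08}. So the inclusion of any finite dimensional operator system in $\mathscr A''=M'\ovt M'$ is a point-ultraweak limit of completely positive contractions into $\mathscr A$. Therefore \eqref{eq:min} holds for all $y_j\in M'\ovt M'$.

Take $x_1,\dots,x_n\in\Sigma$, and let $y_j$ be right multiplication by $\Delta(x_j)^*$. Each $\Delta(x_j)y_j$ fixes the vector $1$. By Fell's absorption principle, \eqref{eq:min} becomes $n\leq\|\sum_jx_j\|$. Kesten's criterion shows that $\Sigma$ is amenable.
\end{proof}

\subsection{From residues to chambers}

\begin{proposition}\label{prop:descent}
Let $\Theta$ be $\Gamma$ or $\Lambda$, and let $\Sigma$ be a commensurated subgroup of $\Theta$. If there is a nonzero $\Sigma$-invariant observable on $\cR_\eps$, then $\Sigma$ is $\eps$-localized.
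\end{proposition}

\begin{proof}
For $k<|S|$, let $\mathscr E_k$ be the set of observables on the residues of rank $k$ that are invariant under some finite index subgroup of $\Sigma$. This set is stable under conjugation by $\Delta(\Theta)$. Let $k$ be minimal such that $\mathscr E_k\neq\{0\}$.

Suppose that $k>0$. The elements of $\mathscr E_k$ vanish on spherical residues. Otherwise, sharing each $E_R$ equally among the chambers of $R$ would give a nonzero element of $\mathscr E_0$. Let $E,E'\in\mathscr E_k$. The operators $E_R^{1/2}E'_{R'}E_R^{1/2}$ form an observable on pairs of residues, invariant under a finite index subgroup of $\Sigma$. Push it forward by $(R,R')\mapsto\proj_R(R')$. By minimality of $k$ and Lemma~\ref{lem:residues}(i),
\[
E'_{R'}E_R=0\qquad\text{unless }\widehat R=\widehat{R'}.
\]
For $R_0\in\cR_\eps$, let $e_{R_0}$ be the supremum of the supports of all $E_R$ with $E\in\mathscr E_k$ and $\widehat R=R_0$. These projections are pairwise orthogonal. They form a nonzero observable on $\cR_\eps$ that commutes with $\Delta(\Theta)$, hence with $\Delta(M)$. This contradicts Lemma~\ref{lem:no-invariant}.

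So $k=0$. The supremum of the supports of the operators $|E|$, $E\in\mathscr E_0$, lies in $\Delta(M)'\cap(M\ovt M)$, so it equals $1$. Average countably many elements of $\mathscr E_0$ over their finite $\Sigma$-orbits and take a convex combination. This gives a $\Sigma$-invariant observable $E$ on $\Ch(X_\eps)$ with $|E|$ injective. Then $(|E|^{-1/2}E_i|E|^{-1/2})_i$ is a normalized $\Sigma$-invariant observable, and Lemma~\ref{lem:tight} applies.
\end{proof}

\subsection{A stationary operator-valued measure}

Let $\mathscr G$ be a second countable locally compact group with a measure preserving action on a standard probability space $\Omega$. Let $c:\mathscr G\times\Omega\to\cU(M\ovt M)$ be a measurable cocycle. Define a unitary representation of $\mathscr G$ on $\rL^2(\Omega;H\otimes H)$ by
\[
(U_g\xi)(g\omega)=c(g,\omega)\xi(\omega).
\]
It preserves the unit ball of $\mathscr M=\rL^\infty(\Omega)\ovt M\ovt M$. The group $\mathscr G$ acts by $\Ad U_g$ on $\mathscr P=\rL^\infty(\Omega)\ovt M\ovt\rB(H)$, and this action commutes with that of $\Gamma$.

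A \emph{field of observables} is defined like an observable, with $\mathscr P$ in place of $M\ovt\rB(H)$. On a given countable $\Gamma$-set, fields of observables are square integrable elements of a semifinite von Neumann algebra, on which $\mathscr G$ acts preserving the trace.

\begin{proposition}\label{prop:walk}
Let $\mu\in\operatorname{Prob}(\mathscr G)$ and let $\emptyset\neq\mathscr I\subset\{+,-\}$. Let $\mathscr G_1$ be the closed subgroup generated by the support of $\mu$, and put $\mathscr G_2=\{h\in\mathscr G\mid h\mu h^{-1}=\mu\}$. At least one of the following holds.
\begin{enumerate}[$(\rm a)$]
\item For some $\eps\in\mathscr I$, there is a nonzero $\mathscr G_1$-invariant field of observables on $\cR_\eps$.
\item There is a $\Gamma$-equivariant ucp map from $\rC(\prod_{\eps\in\mathscr I}X_\eps^c)$ to the algebra of $\mathscr G_2$-fixed elements of $\mathscr P$.
\end{enumerate}
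\end{proposition}

\begin{proof}
Put $Y=\prod_{\eps\in\mathscr I}\overline X_\eps$. For $f\in\rC(Y)$, let $\Phi_0(f)\in\mathscr P$ act on the last tensor factor $H=\ell^2(\Gamma)$ as multiplication by $\gamma\mapsto f((\gamma^{-1}o_\eps)_\eps)$. The map $\Phi_0$ is $\Gamma$-equivariant. Put $\mu_n=\frac1n\sum_{k=1}^n\mu^{*k}$ and
\[
\Phi(f)=\lim_n\int U_g\Phi_0(f)U_g^*\dd\mu_n(g).
\]
Here and below, limits in $n$ are ultraweak and are taken along a fixed free ultrafilter. The map $\Phi$ is ucp and $\Gamma$-equivariant, and its values are $\mu$-stationary. The same is true of its extension to bounded Borel functions.

Let $Y_\eps\subset\overline X_\eps$ be the set of chambers and singular points. Lemma~\ref{lem:residues}(ii) gives an equivariant Borel map $r_\eps:Y_\eps\to\cR_\eps$, which we take to be the identity on chambers. The operators
\[
E_R=\Phi\bigl(1_{\{y\in Y\mid y_\eps\in r_\eps^{-1}(R)\}}\bigr)\qquad(R\in\cR_\eps)
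\]
form a $\mu$-stationary field of observables. A stationary vector in a unitary representation is fixed by the support of $\mu$. So (a) holds unless these fields vanish for all $\eps\in\mathscr I$.

Assume that they vanish. Then $\Phi$ is carried by the points whose coordinates are all regular. By Proposition~\ref{prop:finite}, (b) will follow once we show that $\Phi(f)$ is $\mathscr G_2$-fixed for every $f\in\rC(Y)$.

Fix $h\in\mathscr G_2$, and put $c_h=c(h,\cdot)\in\cU(\mathscr M)$ and $T=\Phi_0(f)$. Since $h$ preserves $\mu_n$ under conjugation,
\[
U_h^*\Phi(f)U_h=\lim_n\int U_g\,c_h^*Tc_h\,U_g^*\dd\mu_n(g).
\]
Let $\xi,\xi'$ lie in the unit ball of $\mathscr M$, and put $\xi_g=U_g^*\xi$ and $\xi'_g=U_g^*\xi'$. These vectors lie in the same unit ball. It suffices to prove that
\begin{equation}\label{eq:invariance}
\lim_n\int\bigl|\langle Tc_h\xi_g,c_h\xi'_g\rangle-\langle T\xi_g,\xi'_g\rangle\bigr|\dd\mu_n(g)=0 .
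\end{equation}

As $\Phi$ gives no mass to chambers, we have $\lim_n\int\|P_F\xi_g\|^2\dd\mu_n(g)=0$ whenever $\eps\in\mathscr I$ and $F$ is $\eps$-bounded. Two sequences at bounded distance have the same visual limit. So for $\gamma_0\in\Gamma$, the function
\[
\gamma\mapsto f((\gamma^{-1}\gamma_0^{-1}o_\eps)_\eps)-f((\gamma^{-1}o_\eps)_\eps)
\]
is arbitrarily small outside a union of $\eps$-bounded sets, $\eps\in\mathscr I$. It follows that
\begin{equation}\label{eq:commutator}
\lim_n\int\|(Tx-xT)\xi_g\|\dd\mu_n(g)=0
\qquad\text{for }x\in(\rL^\infty(\Omega)\ovt M)\otimes_{\rm alg}\C[\Gamma].
\end{equation}

Given $t>0$, Kaplansky's theorem provides a contraction $x$ in this algebra with $\|x-c_h\|_2<t$. Then $\|x^*x-1\|_2<2t$. Since $\xi_g$ and $\xi'_g$ are contractions in $\mathscr M$, the integrand in \eqref{eq:invariance} is at most
\[
2t\|f\|+\|(Tx-xT)\xi_g\|+|\langle T\xi_g,(x^*x-1)\xi'_g\rangle|\leq4t\|f\|+\|(Tx-xT)\xi_g\| .
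\]
Together with \eqref{eq:commutator}, this proves \eqref{eq:invariance}.
\end{proof}

\subsection{W$^*$-superrigidity}

\begin{theorem}\label{thm:localized}
The subgroup $B_\eps$ is $\eps$-localized for both signs $\eps$.
\end{theorem}

\begin{proof}
\emph{Each of $B_+$ and $B_-$ is localized for some sign.}
Take $\mathscr G=G_+\times G_-$ and $\Omega=\mathscr G/\Gamma$. Let $c$ be the composition of the cocycle of a Borel section with $\gamma\mapsto\Delta(u_\gamma)$. Then $\mathscr P$ is the algebra of bounded measurable functions $T:\mathscr G\to M\ovt\rB(H)$ such that
\[
T(g\gamma)=\Delta(u_\gamma)^*T(g)\Delta(u_\gamma)\qquad(\gamma\in\Gamma),
\]
and $\mathscr G$ acts by left translation. A $G_{-\eps}$-fixed element $T$ is a function on $G_\eps$, and its average over $K_\eps$ commutes with $\Delta(B_\eps)$. This averaging map is normal, ucp and $\Gamma$-equivariant. It is faithful because $G_\eps=K_\eps p_\eps(\Gamma)$.

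Apply Proposition~\ref{prop:walk} with $\mathscr I=\{+,-\}$ and a measure $\mu$ whose support is $G_{-\eps}$. Then $\mathscr G_1=G_{-\eps}$ and $\mathscr G_2\supset G_\eps$. In case (b), averaging and Lemma~\ref{lem:amenable} would make $B_{-\eps}$ amenable. So (a) holds. Averaging gives a nonzero $B_\eps$-invariant observable on $\cR_+$ or on $\cR_-$, and Proposition~\ref{prop:descent} applies.

\smallskip
\emph{They are not localized for the same sign.}
View $B_+$ as a lattice in $G_-$. Choose a compact set $C\subset G_-$ whose image in $B_+\backslash G_-$ has more than half of the total volume. For $g\in\Gamma$, the sets $B_+C$ and $gB_+C$ both fill more than half of $(B_+\cap gB_+g^{-1})\backslash G_-$, so they meet. Hence $\Gamma=B_+FB_+$, where $F=p_-^{-1}(CC^{-1})$ is covered by finitely many cosets of $B_-$. If $B_+$ and $B_-$ were both $\eps$-localized, then $\Gamma$ would be $\eps$-localized. This contradicts Lemma~\ref{lem:no-invariant}.

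\smallskip
\emph{The signs are not exchanged.}
Suppose that $B_+$ is $(-)$-localized and that $B_-$ is $(+)$-localized. A $(+)$-localized subset of $\Lambda$ is contained in $\{\lambda\mid\|P_Fv_\lambda\|_2\geq1/2\}$ for some finite union $F$ of left cosets of $B_+$. By Lemma~\ref{lem:support}(ii), it is also $(-)$-localized, so it is finite. By Lemma~\ref{lem:support}(i), there is then a finite set $\Xi\subset\Lambda$ such that $\sum_{\lambda\in\Xi}|\widehat{u_g}(\lambda)|^2\geq1/2$ for all $g\in B_-$. This is impossible for an infinite orthonormal family.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:buildings}]
We apply Theorem~\ref{thm:criterion}. Conditions (A) and (B) hold by Proposition~\ref{prop:AB}, and hypothesis (i) is Theorem~\ref{thm:localized}.

For (ii), let $N\lhd\Lambda$, and let $\Sigma<\Lambda$ be a nonamenable $(-)$-localized subgroup with finite conjugation orbits in $N$. There is a probability measure $\mu$ with support $N$ that is invariant under conjugation by $\Sigma$. Apply Proposition~\ref{prop:walk} with $\mathscr G=\Lambda$, with $\Omega$ a point, with $c(\lambda)=\Delta(v_\lambda)$ and with $\mathscr I=\{+\}$.

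Suppose that (b) holds, and let $\Phi_+$ be the resulting map. Lemma~\ref{lem:tight} gives a normalized $\Sigma$-invariant observable $E$ on $\Ch(X_-)\subset X_-^c$. The formula
\[
\Phi(f)=\sum_{y\in\Ch(X_-)}E_y^{1/2}\,\Phi_+\bigl(f(\cdot,y)\bigr)\,E_y^{1/2}
\]
defines a $\Gamma$-equivariant ucp map on $\rC(X_+^c\times X_-^c)$ whose range commutes with $\Delta(\Sigma)$. This contradicts Lemma~\ref{lem:amenable}. So (a) holds, and $N$ is $(+)$-localized by Proposition~\ref{prop:descent}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:KM}]
By Section~\ref{sec:twin}, the group $\Gamma$ satisfies the hypotheses of Theorem~\ref{thm:buildings}.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Corollary~\ref{cor:connes}]
In both cases $q\geq|S|$, so Theorem~\ref{thm:KM} applies. The group $\Gamma$ is simple by \cite{CR09} and finitely presented by \cite{AM97}. Property~(T) follows from \cite{DJ02} in the first case, as explained in \cite[Corollary~21]{CR09}, and from \cite[Proposition~4.1]{CT26} in the second.
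\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:out}]
By Theorem~\ref{thm:KM}, every automorphism of $\rL(\Gamma)$ has the form $u_g\mapsto\chi(g)u_{\varphi(g)}$ up to an inner one. Suppose that $\chi(g)u_{\varphi(g)}=wu_gw^*$ for all $g$. The moduli of the Fourier coefficients of $w$ are invariant under the maps $h\mapsto\varphi(g)hg^{-1}$, so some $h\in\Gamma$ has a finite orbit. Then $\varphi=\Ad h$ on a finite index subgroup, and hence everywhere because $\Gamma$ is icc. The same argument shows that $u_h^*w$ is a scalar, so $\chi=1$. This gives the description of $\Out(\rL(\Gamma))$.

An amenable normal subgroup of $\Gamma$ has amenable normal closure in $G_+$, so it is trivial. By \cite{BKKO17}, $\rC^*_r(\Gamma)$ has a unique tracial state. Any isomorphism $\rC^*_r(\Lambda)\to\rC^*_r(\Gamma)$ therefore preserves the canonical traces and extends to the group von Neumann algebras. Theorem~\ref{thm:KM} gives $\Lambda\cong\Gamma$.
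\end{proof}

\end{document}
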